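\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\calclayout
\newtheorem{dummy}{anything}[section]
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem{lemma}[dummy]{Lemma}
\newtheorem{proposition}[dummy]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[dummy]{Definition}
\newtheorem{example}[dummy]{Example}
\newtheorem{remark}[dummy]{Remark}
\newtheorem*{question}{Question}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bF}{\mathbb F}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bC}{\mathbb C}
\newcommand{\ZG}{\bZ G}
\newcommand{\wM}{\widetilde M}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\Wh}{Wh}

\begin{document}

\title[Free actions on $S^n\times S^n$]{Free Actions of Finite Groups on $S^n\times S^n$ and Minimal Euler Characteristics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the finite groups which act freely, preserving orientation, on a finite complex homotopy equivalent to $S^n\times S^n$ for some $n$. They are the groups of rank at most two in which no subgroup $\bZ/p\times\bZ/p$ has its subgroups of order $p$ permuted transitively by its normalizer. For groups of odd order and for $2$-groups we obtain smooth actions on $S^n\times S^n$ itself. This decides, for these groups, whether the minimal Euler characteristic $q_{2n}(G)$ of Adem and Hambleton ever vanishes. We also find the asymptotic value of $q_{2n}((\bZ/p)^r)$ for $p$ odd and $r\geq 3$: it grows like $n^{r-1}$ if $r$ is odd, and like $n^{r-2}$ if $r$ is even.
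\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:one}

Let $M$ be a closed orientable $2n$-manifold, $n\geq 2$, with finite fundamental group $G$ and $(n-1)$-connected universal cover. How small can its Euler characteristic be? Adem and Hambleton \cite{AH} write $q_{2n}(G)$ for the least value of $(-1)^n\chi(M)$, and their estimates include
$$e_n(G)\leq q_{2n}(G)\leq 2\mu_n(G).$$
Here $e_n(G)$ is formed from alternating sums of Betti numbers of $G$, and $\mu_n(G)$ is Swan's minimal partial Euler characteristic of a free resolution. For $G\neq 1$ we have $q_{2n}(G)\geq 0$ \cite[\S 2]{AH}. If $\chi(M)=0$, then $n$ is odd and $G$ acts freely on a manifold with the cohomology ring of $S^n\times S^n$. The extreme case therefore leads to a problem which goes back to Conner \cite{Co} and Lewis \cite{Le}.

\begin{question}
Which finite groups act freely on $S^n\times S^n$ for some $n$?
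\end{question}

For a single sphere the answer is due to Swan \cite{Sw} in the setting of finite complexes, and to Madsen, Thomas and Wall \cite{MTW} for manifolds. We give the analogue of Swan's theorem for two spheres of equal dimension. The \emph{rank} of $G$ is the largest $r$ such that $G$ contains $(\bZ/p)^r$ for some prime $p$.

\begin{definition}
A finite group $G$ satisfies the \emph{orbit condition} if it has rank at most two and, for every prime $p$ and every subgroup $V\cong\bZ/p\times\bZ/p$, the normalizer $N_G(V)$ has more than one orbit on the $p+1$ subgroups of order $p$ in $V$.
\end{definition}

A statement holds for \emph{sufficiently divisible} $N$ if it holds for all positive multiples of some integer. An action on a complex $X\simeq S^n\times S^n$ \emph{preserves orientation} if it is trivial on $H^{2n}(X;\bZ)$. Our main result is:

\begin{thma}
The following are equivalent for a finite group $G$.
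\begin{enumerate}
\item For some $n\geq 1$, the group $G$ acts freely, preserving orientation, on a finite complex homotopy equivalent to $S^n\times S^n$.
\item Such an action exists whenever $n+1$ is sufficiently divisible.
\item $G$ satisfies the orbit condition.
\end{enumerate}
Moreover, if $G$ fails the orbit condition, then $q_{2n}(G)>0$ for all $n\geq 2$.
\end{thma}

\begin{remark}
The rank restriction is due to Conner \cite{Co} and Heller \cite{He}. Oliver \cite{Ol} excluded $A_4$ (see also \cite{RSY}), and Okay and Yal\c c\i n \cite[Theorem 5.1]{OY} excluded $(\bZ/p)^2\rtimes SL_2(p)$ for $p$ odd. Both results are contained in Theorem A. In the other direction, Hambleton \cite{Ha} treated products of two periodic groups. Hambleton and \"Unl\"u \cite{HU1,HU2} treated the odd order subgroups of the Lie group $G_2$ and some families of $p$-groups, including the extraspecial groups of order $p^3$. The constructions of Adem and Smith \cite{AS} and Jackson \cite{Ja} cover many more groups, but they do not produce spheres of equal dimension.
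\end{remark}

\begin{example}
Let $p$ be odd. The affine group $\bF_{p^2}\rtimes\bF_{p^2}^{\times}$ has rank two and contains none of the groups just excluded, but it fails the orbit condition. Its subgroup of index two satisfies the condition.
\end{example}

If $|G|$ is odd or a power of $2$, then no orbit can have size $p+1$, and the orbit condition only bounds the rank. For these groups we obtain actions on the standard manifold.

\begin{thmb}
Let $G\neq 1$ be a group of odd order or a finite $2$-group. If $G$ has rank at most two, then it acts freely and smoothly on $S^n\times S^n$, preserving orientation, whenever $n+1$ is sufficiently divisible. Hence $q_{2n}(G)=0$ for some $n$ if and only if $G$ has rank at most two.
\end{thmb}

We do not prove the existence of smooth actions for the remaining groups in Theorem A; see Section \ref{sec:seven}.

For $E_r=(\bZ/p)^r$ with $r\geq 3$, the two Adem--Hambleton estimates have different orders of growth in $n$, namely $n^{r-2}$ and $n^{r-1}$. Which one is correct depends on the parity of $r$.

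\begin{thmc}
Fix an odd prime $p$ and $r\geq 3$, and let $n\to\infty$.
\begin{enumerate}
\item If $r$ is odd, then $q_{2n}(E_r)=\dfrac{n^{r-1}}{(r-1)!}+O(n^{r-2})$.
\item If $r$ is even, and $k_0\in\{r/2-1,\,r/2\}$ has the same parity as $n$, then
$$q_{2n}(E_r)=\left(\frac12+\frac{r}{2^{r-1}}\binom{r-2}{k_0}\right)\frac{n^{r-2}}{(r-2)!}+O(n^{r-3}).$$
\end{enumerate}
\end{thmc}

\begin{example}
We have $q_{2n}(E_3)\sim n^2/2$ and $q_{2n}(E_5)\sim n^4/24$. In between, $q_{2n}(E_4)\sim n^2/2$ for $n$ even and $q_{2n}(E_4)\sim 3n^2/4$ for $n$ odd.
\end{example}

The plan of the paper is as follows. Section \ref{sec:two} shows that the orbit condition is necessary. In Section \ref{sec:three} we construct smooth actions of the Sylow subgroups, using virtual representations which become vector bundles over a linear sphere. These actions are assembled by bordism in Section \ref{sec:four}, and the surgery obstruction for groups of odd order is computed in Section \ref{sec:five}. Section \ref{sec:six} contains the proof of Theorem C, and Section \ref{sec:seven} lists some open questions.

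\section{Cohomological restrictions on free actions}\label{sec:two}

Let $V\cong\bZ/p\times\bZ/p$, and let $A=\bF_p[x,y]\subset H^*(V;\bF_p)$ be the subring generated by first Chern classes. We grade $A$ by polynomial degree and evaluate its elements at points of $V$. The ring $H^*(V;\bF_p)$ is free over $A$, and every integral class of even degree reduces into $A$. The Steenrod powers $\cP^i$ preserve $A$, where $\cP^i=Sq^{2i}$ if $p=2$. The operation $\cP^1$ acts on $A$ as the derivation
$$\partial=x^p\frac{\partial}{\partial x}+y^p\frac{\partial}{\partial y}.$$
For $p=2$ the next result is a case of Oliver's lemma \cite[Lemma 1]{Ol}.

\begin{lemma}\label{lem:descent}
Suppose that $W\subset GL(V)$ is transitive on the lines of $V$. Then there is no pair of coprime $W$-invariant forms $f,g\in A$ of the same degree $N\geq 1$ for which the ideal $(f,g)$ is closed under all the $\cP^i$.
\end{lemma}

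\begin{proof}
Take such a pair with $N$ minimal. Some non-zero linear combination of $f$ and $g$ vanishes on a given line. It is invariant, so it vanishes on all $p+1$ lines, and therefore $N>p$.

We claim that an invariant form $h$ of degree $p-1$ is zero. It is constant on the non-zero points of each line, so by transitivity it takes a single value $c$ on $V\setminus 0$. A polynomial of degree less than $2(p-1)$ sums to zero over $V$. Hence $(p^2-1)c=0$ and $c=0$. Thus $h$ vanishes on $p+1$ lines, and $h=0$.

Now write $\partial f=h_1f+h_2g$ and $\partial g=h_3f+h_4g$, with $h_i$ of degree $p-1$. Since $f$ and $g$ are coprime of degree greater than $p-1$, the $h_i$ are unique. They are therefore invariant, and so $\partial f=\partial g=0$.

At a point $z\in V\setminus 0$, Euler's formula gives $(\partial f)(z)=Nf(z)$ and $(\partial g)(z)=Ng(z)$. As $f(z)$ and $g(z)$ are not both zero, $p$ divides $N$. So $f$ and $g$ are killed by $\partial$ and by the Euler derivation. These two derivations are independent over $A$, so all partial derivatives of $f$ and $g$ vanish. Hence $f=f_0^p$ and $g=g_0^p$, where $f_0,g_0$ are coprime and invariant.

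Finally, $(\cP^if_0)^p=\cP^{pi}f$ lies in $(f_0^p,g_0^p)$. Since $A$ is free over its subring of $p$-th powers, it follows that $\cP^if_0\in(f_0,g_0)$. The same holds for $g_0$, which contradicts the minimality of $N$.
\end{proof}

\begin{proposition}\label{prop:necessary}
If $G$ acts freely, preserving orientation, on a finite complex $X$ with the integral cohomology ring of $S^n\times S^n$, then $G$ satisfies the orbit condition.
\end{proposition}

\begin{proof}
If $n$ is even, then $|G|$ divides $\chi(X)=4$ and there is nothing to prove. Let $n=2N-1$. An element $g\neq 1$ acts on $H^n(X;\bZ)$ by a matrix of finite order in $SL_2(\bZ)$, which has trace $2$ by the Lefschetz theorem. So the action on cohomology is trivial. The rank of $G$ is at most two by \cite{Co,He}.

Let $V\cong\bZ/p\times\bZ/p$ be a subgroup. A basis of $H^n(X;\bZ)$ transgresses to two classes in $H^{2N}(G;\bZ)$. Their restrictions $f,g\in A$ are invariant under $N_G(V)$. Consider the mod $p$ spectral sequence of $X\to X/V\to BV$. If $f=g=0$ it collapses, which is impossible because $X/V$ is finite. Otherwise $d_{n+1}$ is injective on the top row, and there are no later differentials. The kernel of $H^*(V;\bF_p)\to H^*(X/V;\bF_p)$ is then generated by $f$ and $g$. It has finite codimension and is closed under Steenrod operations. So $f,g$ are coprime and $(f,g)\subset A$ is closed under the $\cP^i$. By Lemma \ref{lem:descent}, $N_G(V)$ is not transitive on lines.
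\end{proof}

\section{Sphere bundles over linear spheres}\label{sec:three}

In this section $G$ satisfies the orbit condition. For a Sylow $p$-subgroup $P\neq 1$, let $Z$ be the group of central elements of $P$ of order dividing $p$. It has rank one or two. We will repeatedly use the following consequence of the rank bound: a central subgroup $\bZ/p\times\bZ/p$ of a subgroup of $P$ contains all the elements of order $p$ in that subgroup.

Strongly closed central subgroups play a similar role in \cite{Ja}, and bundles over spheres with rank one isotropy are the basis of \cite{AS,ADU}. The new point here is a choice of virtual character which allows the fibre and the base to have the same dimension.

\begin{lemma}\label{lem:fusion}
If $|Z|=p$, then no element of $P\setminus Z$ is conjugate in $G$ to an element of $Z$.
\end{lemma}

\begin{proof}
By the Alperin--Goldschmidt fusion theorem \cite{Go}, conjugation in $G$ between elements of $P$ is generated by the groups $N_G(T)$, where $T\subset P$ contains its centralizer in $P$. It suffices to show that each such $N_G(T)$ normalizes $Z$.

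Let $V$ be the group of central elements of $T$ of order dividing $p$. Then $Z\subset V$ and $N_G(T)\subset N_G(V)$, so we may assume that $V$ has rank two. The centralizer $C_P(V)$ is a proper subgroup of $P$, in which $V$ is characteristic. The normalizer of $C_P(V)$ in $P$ is strictly larger, so some element of $P$ acts on $V$ by an automorphism of order $p$. This automorphism fixes $Z$ and permutes the other $p$ lines transitively. By the orbit condition, $N_G(V)$ must fix $Z$.
\end{proof}

\begin{proposition}\label{prop:local}
There are class functions $\alpha,\beta\colon G\to\bQ$ with $\alpha(1)=\beta(1)=1$ such that, for sufficiently divisible $N$, the functions $N\alpha$ and $N\beta$ are virtual characters and the following hold for every Sylow subgroup $P$.
\begin{enumerate}
\item On $P$, the function $N\alpha$ is the character of a unitary representation $U$. On each elementary abelian subgroup, $N\beta$ is the character of a representation.
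\item There is a smooth complex $P$-vector bundle $\xi$ of rank $N$ over the sphere $S(U)$ which is stably isomorphic, equivariantly, to $N\beta$. It is trivial if we forget the action.
\item $P$ acts freely on the sphere bundle $Y_P=S(\xi)\cong S^{2N-1}\times S^{2N-1}$.
\end{enumerate}
\end{proposition}

\begin{proof}
We define $\alpha$ and $\beta$ on one Sylow subgroup for each prime. In each case they take equal values on elements conjugate in $G$, and on the generators of any cyclic subgroup. We extend them to $G$ by conjugation, with the value zero on elements not of prime power order. By Artin's induction theorem, $N\alpha$ and $N\beta$ are then virtual characters for sufficiently divisible $N$.

\smallskip
\noindent\emph{Case 1: $Z$ has rank two.} Partition the lines of $Z$ into two non-empty $N_G(Z)$-invariant sets $\mathcal A$ and $\mathcal B$. Take the sum of the non-trivial characters of $Z$ with kernel in $\mathcal A$, induce it to $P$, and divide by the degree to obtain $\alpha$. Define $\beta$ in the same way from $\mathcal B$. Both functions are supported on $Z$, which contains all the elements of order $p$. By Burnside's theorem, elements of $Z$ which are conjugate in $G$ are conjugate in $N_G(P)\subset N_G(Z)$. So $\alpha$ and $\beta$ have the required invariance.

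Let $\xi$ be the product bundle whose fibre has character $N\beta$. A line in $\mathcal B$ acts freely on $S(U)$, and a line in $\mathcal A$ acts freely on the unit sphere of the fibre. This proves (1)--(3).

\smallskip
\noindent\emph{Case 2: $Z$ has order $p$.} Define $\alpha$ and $\beta$ on $P$ by the table
$$
\begin{array}{c|cccc}
 & 1 & Z\setminus 1 & \text{order $p$, not in $Z$} & \text{order}>p\\ \hline
\alpha & 1 & -1/(p-1) & 0 & 0\\
\beta & 1 & 1 & -1/(p-1) & 0
\end{array}
$$
They have the required invariance by Lemma \ref{lem:fusion}. The function $\alpha$ is a positive multiple of the character induced from the sum of the non-trivial characters of $Z$. So $U$ exists and $Z$ acts freely on $S(U)$.

Let $C\neq Z$ be a subgroup of order $p$. The group $CZ$ is central in $C_P(C)=N_P(C)$, so it contains all the elements of order $p$ there. Hence the restriction of $\beta$ to $C_P(C)$ is a positive multiple of the character induced from the sum of the non-trivial characters of $CZ/Z$. We conclude:
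\begin{itemize}
\item[$(*)$] on $C_P(C)$, the function $N\beta$ is the character of a representation in which $C$ fixes no non-zero vector.
\end{itemize}
Every elementary abelian subgroup of $P$ lies in $Z$ or in some $CZ$, so (1) follows.

An isotropy group $H$ of $S(U)$ meets $Z$ trivially, and $H\times Z$ has rank at most two. So $H$ has at most one subgroup of order $p$. The singular set of $S(U)$ is therefore the \emph{disjoint} union of the fixed spheres $S(U)^C$, for $C\neq Z$ of order $p$.

Write $N\beta=U_+-U_-$ with $U_\pm$ representations of $P$. We construct an equivariant monomorphism of product bundles $U_-\to U_+$ over $S(U)$. For one $C$ in each conjugacy class, $(*)$ provides a $C_P(C)$-linear injection $U_-\to U_+$. Use it over all of $S(U)^C$, and translate by $P$. This defines the monomorphism over the singular set. The rest of $S(U)$ consists of free cells of dimension at most $2N-1$. The space of linear injections $\bC^k\to\bC^{k+N}$ is $2N$-connected, so the monomorphism extends over these cells. We may take it to be smooth.

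Let $\xi$ be the cokernel. The same connectivity shows that the monomorphism is non-equivariantly homotopic to a constant one, which gives (2). By $(*)$, the group $C$ acts freely on $S(\xi)$ over $S(U)^C$, which gives (3).
\end{proof}

Taking $G=P$ proves the existence statement of Theorem B for all groups of prime power order.

\begin{example}
Let $P$ be extraspecial of order $p^3$ and odd exponent $p$. Take $U$ faithful and irreducible, $U_-$ the trivial one-dimensional representation, and $U_+$ a sum of $p+1$ non-trivial linear characters with distinct kernels. Then $(*)$ holds for $U_+-U_-$. The construction gives a smooth free action on $S^{2p-1}\times S^{2p-1}$, whose existence was proved in \cite{HU2} by surgery.
\end{example}

\section{The proof of Theorem A}\label{sec:four}

We first fix some notation from surgery theory \cite[Chapters 1 and 5]{Wa}. Let $\tau$ be a virtual complex representation of $G$. A \emph{$\tau$-manifold} is a closed smooth manifold $M$ with a map to $BG$ and an isomorphism of its stable tangent bundle with the pull-back of $\tau$. Its $G$-covering $\wM$ is framed.

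Suppose that $\dim M=2n\geq 6$ and that $M\to BG$ is $n$-connected. Then $\pi_n(M)\cong H^n(\wM;\bZ)$ carries a non-singular intersection form $\lambda$ over $\ZG$ and a self-intersection form $\mu$. Connected sum with $S^n\times S^n$ adds a hyperbolic plane. If $\mu(e)=0$ and $\lambda(e,f)=1$, then surgery on $e$ removes one. For $n$ odd, the coefficient of $1\in G$ in $\mu$ is the Kervaire form $\phi\colon H^n(\wM;\bZ)\to\bZ/2$. It vanishes on every class which extends over a framed null-bordism of $\wM$ \cite{Br}.

We also use the complexes of Benson and Carlson \cite{BC}. In the derived category of $\ZG$, a class $\zeta\in H^{n+1}(G;\bZ)$ is a morphism $\bZ[-n-1]\to\bZ$. Its cone $K(\zeta)$ has cohomology $\bZ$ in degrees $0$ and $n$. Put $K(\zeta_1,\zeta_2)=K(\zeta_1)\otimes K(\zeta_2)$. A complex is \emph{perfect} if it is isomorphic to a bounded complex of finitely generated projective modules. It then has a class in the finite group $\widetilde K_0(\ZG)$.

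Let $G\neq 1$ satisfy the orbit condition, and let $N>4$ be as in Proposition \ref{prop:local}. We set
$$n=2N-1,\qquad \tau=N\alpha+N\beta,\qquad \zeta_1=c_N(N\alpha),\qquad \zeta_2=c_N(N\beta),$$
where $c_N$ is the Chern class in $H^{n+1}(G;\bZ)$, and we write $K=K(\zeta_1,\zeta_2)$. The use of bordism over a two-stage Postnikov system in the next proof follows Hambleton and \"Unl\"u \cite{HU2}.

\begin{proposition}\label{prop:global}
The complex $K$ is perfect. There is a $\tau$-manifold $M^{2n}$ with $M\to BG$ $n$-connected, and there are invariant classes $\iota_1,\iota_2\in H^n(\wM;\bZ)$, such that:
\begin{enumerate}
\item $\langle\iota_1\iota_2,[\wM]\rangle=1$;
\item $\wM$ bounds a framed manifold over which $\iota_1$ extends;
\item there is a morphism $K\to C^*(\wM)$ which is an isomorphism on cohomology in degrees $0$ and $2n$, and has image $H=\bZ\iota_1\oplus\bZ\iota_2$ in degree $n$.
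\end{enumerate}
\end{proposition}

\begin{proof}
Let $B$ be the homotopy fibre of $(\zeta_1,\zeta_2)\colon BG\to K(\bZ^2,n+1)$. Its universal cover is $K(\bZ^2,n)$, with invariant fundamental classes $\iota_1,\iota_2$. If $Y$ is a free $G$-complex, a lift of $Y/G\to BG$ to $B$ is a null-homotopy of the two classes $\zeta_i$. It extends the unit $\bZ\to C^*(Y)$ to morphisms $K(\zeta_i)\to C^*(Y)$, which send the generator in degree $n$ to $\pm\iota_i$. Their cup product is a morphism $K\to C^*(Y)$. The same applies to subgroups of $G$.

Let $P$ be a Sylow subgroup. The tangent bundle of the disc bundle $D(\xi)$ is equivariantly and stably isomorphic to $U\oplus\xi$, and hence to $\tau$. So $Y_P/P$ is a $\tau$-manifold, and the framing of $Y_P$ extends over $D(\xi)$. The class $\zeta_1$ restricts to the Euler class of $U$, and $\zeta_2$ pulls back to the equivariant Euler class of $\xi$. The canonical null-homotopies of Euler classes on sphere bundles give a lift $Y_P/P\to B$. For this lift, $\iota_1$ is pulled back from a generator of $H^n(S(U))$, and $\iota_2$ restricts to a generator on each fibre of $S(\xi)$.

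It follows that $\langle\iota_1\iota_2,[Y_P]\rangle=\epsilon_P=\pm1$, and that $K\to C^*(Y_P)$ is an isomorphism over $\bZ P$. Thus $K$ is perfect over every Sylow subgroup. A high syzygy of $K$ is then a cohomologically trivial lattice, which is projective \cite[Chapter VI, \S 8]{Bro}. So $K$ is perfect over $\ZG$.

Choose one Sylow subgroup for each prime dividing $|G|$. Their indices have no common factor, so there are integers $k_P$ with $\sum_P k_P\epsilon_P[G:P]=1$. Consider the class
$$\sum_P k_P\,[Y_P/P\to B]$$
in the bordism group of $\tau$-manifolds over $B$. The $G$-covering of $Y_P/P$ consists of $[G:P]$ copies of $Y_P$, so $\iota_1\iota_2$ has the value $1$ on the covering of this class. By surgery below the middle dimension \cite[Theorem 1.2]{Wa}, the class has a representative with $M\to B$ $n$-connected. Property (1) is a bordism invariant, and it implies (3). For (2), take the covering of the bordism together with copies of the disc bundles $D(\xi)$.
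\end{proof}

Since $n$ is odd, (1) says that the cup product form is unimodular on $H$. We obtain an orthogonal splitting of $\ZG$-modules
$$H^n(\wM;\bZ)=H\perp F.$$
By (3), the cone of $K\to C^*(\wM)$ has cohomology $F$, concentrated in degree $n$. This cone is perfect, so the lattice $F$ is projective, and $[F]=\pm[K]$ in $\widetilde K_0(\ZG)$. As in Swan's theorem, we remove this class by passing to powers.

\begin{lemma}\label{lem:powers}
Fix one value $N_1$ of $N$ as above, and let $\eta_1,\eta_2$ be the corresponding Chern classes. If $N=aN_1$ with $a$ sufficiently divisible, then $\zeta_i=\eta_i^a$. In that case $K$ is an iterated extension of $a^2$ even shifts of $K(\eta_1,\eta_2)$.
\end{lemma}

\begin{proof}
Write the total Chern class of $N_1\alpha$, or of $N_1\beta$, as $c'+c''$, where $c'=1+c_1+\dots+c_{N_1}$. By Proposition \ref{prop:local}(1), the terms of $c''$ restrict to zero on every elementary abelian subgroup. By Quillen's theorem \cite{Qu} they lie in the nilradical of the Noetherian ring $H^{\rm even}(G;\bZ)$. This ideal is killed by $|G|$, and its $t$-th power is zero for some $t$.

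For sufficiently divisible $a$, the order of $G$ divides $\binom aj$ for $1\leq j<t$. Then $(c'+c'')^a=(c')^a$, whose top term is $\eta_i^a$. For the last statement, the octahedral axiom expresses $K(\eta\eta')$ as an extension of $K(\eta)$ and a shift of $K(\eta')$ by the degree of $\eta$.
\end{proof}

\begin{proof}[The proof of Theorem A]
Clearly (2) implies (1). Proposition \ref{prop:necessary} shows that (1) implies (3). It also gives the final statement, because a closed manifold has the homotopy type of a finite complex.

Assume (3), with $G\neq 1$. By Lemma \ref{lem:powers} we have $[K]=a^2[K(\eta_1,\eta_2)]$, which is zero for sufficiently divisible $a$. So $F$ is stably free. After connected sum with copies of $S^n\times S^n$ we may assume that $F$ is free. Identify $F$ with a summand of $\pi_n(\wM)$, and attach free $G$-orbits of $(n+1)$-cells to $\wM$ along a basis of $F$. The result is a finite, free, simply connected $G$-complex $X$. It has the homology of $S^n\times S^n$, with trivial action.

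It remains to identify its homotopy type. By Proposition \ref{prop:global}(2) we have $\phi(\iota_1)=0$. Replacing $\iota_2$ by $\iota_1+\iota_2$ if necessary, we obtain a symplectic basis of $H$ on which $\phi$ vanishes. The dual homology classes are represented by embedded spheres with trivial normal bundles, meeting transversely in one point \cite{KM}. Hence $S^n\times S^n$ is a connected summand of $\wM$. The collapse map $\wM\to S^n\times S^n$ has degree one, and its kernel on $\pi_n$ is $H^\perp=F$. It extends to a map $X\to S^n\times S^n$ which is a homology equivalence, and therefore a homotopy equivalence.
\end{proof}

\section{The proof of Theorem B}\label{sec:five}

The case of $2$-groups was settled in Section \ref{sec:three}, and the statement about $q_{2n}(G)$ follows from the existence statement and Theorem A. So let $G$ have odd order and rank at most two. We keep the notation of Section \ref{sec:four}, and show that the class of $(F,\lambda,\mu)$ in $L^h_{2n}(\ZG)$ vanishes. We need two known facts about groups of odd order.
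\begin{enumerate}
\item[(a)] The torsion subgroup of $\Wh(G)$ is $SK_1(\ZG)$, and it has odd order \cite{Ol2}.
\item[(b)] The kernel of the multisignature on $L^s_2(\ZG)$ is the summand $L_2(\bZ)=\bZ/2$. See \cite[\S 2.4]{Wa6} or \cite[\S 10]{HT}.
\end{enumerate}

\begin{lemma}\label{lem:simple}
For sufficiently divisible $N$, the module $F$ has a stable basis for which the discriminant of $\lambda$ in $\Wh(G)$ is trivial.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the quotient of $\bQ G$ by the norm element. A finite based complex $C$ with trivial action on its cohomology becomes acyclic over $\Gamma$. It therefore has a Reidemeister torsion $\Delta(C)\in K_1(\Gamma)/\pm G$ \cite{Mi}. A unit of $\bZ$ has finite order, so by (a) the kernel of $\Wh(G)\to K_1(\Gamma)/\pm G$ is $SK_1(\ZG)$.

By Section \ref{sec:four} we may choose $N_1$ so that $K'=K(\eta_1,\eta_2)$ is a finite free complex, and we fix a basis for it. The dual of $K'$ is isomorphic to an even shift of $K'$. Consequently $\Delta(K')\overline{\Delta(K')}$ is the image of an element $u\in\Wh(G)$, and $\bar u\equiv u$ modulo $SK_1(\ZG)$.

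Take $N=aN_1$ as in Lemma \ref{lem:powers}, with $a$ even. Then $K$ has a based model with $\Delta(K)=\Delta(K')^{a^2}$. Give $F$ the stable basis which makes the cone of $K\to C^*(\wM)$ simply equivalent to $F[-n]$. Over $\Gamma$, the complex $C^*(\wM)$ has cohomology $F\otimes\Gamma$, and its torsion with respect to this basis is $\Delta(K)$.

Poincar\'e duality for the closed manifold $M$ is a simple equivalence. So the discriminant $d$ of $\lambda|_F$ maps to $\bigl(\Delta(K)\overline{\Delta(K)}\bigr)^{\pm1}$, which is the image of $u^{\pm a^2}$. Since $a$ is even, $d=v\bar v s$ for some $v\in\Wh(G)$ and $s\in SK_1(\ZG)$. The element $s$ is self-conjugate and has odd order, so it too has the form $v'\bar v'$. A change of basis now makes $d$ trivial.
\end{proof}

\begin{proof}[The proof of Theorem B]
By Lemma \ref{lem:simple}, the form on $F$ defines an element $\theta\in L^s_{2n}(\ZG)$, where $2n\equiv 2\pmod 4$. The action on $\wM$ is free, so its $G$-signature is zero. The summand $H$ contributes nothing, so $\theta$ has zero multisignature. By (b), and because $|G|$ is odd, $\theta$ is detected by the Arf invariant of $\phi$ on the underlying abelian group of $F$.

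The Arf invariant of $\phi$ on $H^n(\wM;\bZ)$ is zero because $\wM$ is a framed boundary. It is zero on $H$ because $\phi(\iota_1)=0$. Hence $\theta=0$.

After connected sum with copies of $S^n\times S^n$, we can therefore remove $F$ by surgery. We obtain a $\tau$-manifold $M'$ whose universal cover is an $(n-1)$-connected framed boundary, with $H^n\cong H$. As in the proof of Theorem A, this cover is $(S^n\times S^n)\,\sharp\,\Sigma$ for some homotopy sphere $\Sigma$. One framed surgery shows that $\Sigma$ bounds a framed manifold. Since $bP_{2n+1}=0$ \cite{KM}, the sphere $\Sigma$ is standard, and $G$ acts freely and smoothly on $S^n\times S^n$.
\end{proof}

\section{Elementary abelian groups of larger rank}\label{sec:six}

In this section $p$ is odd, $E=E_r$ with $r\geq 3$, and cohomology has coefficients in $\bF_p$. Write $H^*(E)=A\otimes\Lambda(a_1,\dots,a_r)$, where now $A=\bF_p[x_1,\dots,x_r]$, and let $A_j$ denote the forms of degree $j$. Put
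$$h_n=\dim H^n(E)=\binom{n+r-1}{r-1},\qquad e_n=h_n-2(h_{n-1}-h_{n-2}+\cdots).$$
Then $\sum e_nt^n=(1-t)^{1-r}(1+t)^{-1}$. So $e_n\geq 0$ and
$$e_n=\frac{n^{r-2}}{2\,(r-2)!}+O(n^{r-3}).$$
By \cite[\S 2]{AH} we have $2\mu_n(E)=e_n+h_n$.

A closed oriented $2n$-manifold $M\to BE$ defines a functional $\sigma\colon H^{2n}(E)\to\bF_p$. Let $\kappa(\sigma)$ be the dimension of the radical of the form $(v,v')\mapsto\sigma(vv')$ on $H^n(E)$. If $M\to BE$ is $n$-connected, then $H^n(E)\subset H^n(M)$, and Poincar\'e duality gives
\begin{equation}\label{eq:euler}
(-1)^n\chi(M)=e_n+\kappa(\sigma)+\nu .
\end{equation}
Here $\nu\geq 0$ is the rank of the cup product form on the orthogonal complement of $H^n(E)$. We must find out how small $\kappa(\sigma)$ can be.

\medskip
\noindent\textbf{\S 6A. Milnor Operations.}
The Milnor operation $Q_i$ acts on $H^*(E)$ as the $A$-linear derivation with $Q_ia_j=x_j^{p^i}$. Write $\sigma=\sum\sigma_k$, where $\sigma_k$ is supported on $A\otimes\Lambda^k$. Only even values of $k$ occur.

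\begin{lemma}\label{lem:milnor}
Let $M\to BE$ be $n$-connected, with $n>4p^{r-1}$. Then $\sigma$ vanishes on the images of $Q_0,\dots,Q_{r-1}$.
\end{lemma}

\begin{proof}
By duality there are classes $w_i\in H^{2p^i-1}(M)=H^{2p^i-1}(E)$ such that $\langle Q_iv,[M]\rangle=\langle w_iv,[M]\rangle$ for all $v$. Since $Q_j$ is a derivation,
$$\langle Q_iQ_jv,[M]\rangle=\langle(Q_jw_i-w_jw_i)\,v,[M]\rangle .$$
The $Q_i$ anticommute, and so do the $w_i$. Hence $Q_iw_j+Q_jw_i=0$ in $H^*(M)$. By the bound on $n$, the same relations hold in $H^*(E)$.

Adjoin commuting variables $t_0,\dots,t_{r-1}$, and put $Q=\sum t_iQ_i$ and $w=\sum t_iw_i$. Then $Qw=0$. The operator $Q$ is the Koszul differential of the $r$ elements $\sum_it_ix_j^{p^i}$ of $A[t]$. For each $t\neq 0$ they have finitely many common zeros, so their zero set has codimension $r$ and they form a regular sequence. As $w$ has positive exterior degree, it follows that $w=Q\omega$. Comparing degrees, we may take $\omega\in H^0(E)$. Thus $w=0$.
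\end{proof}

\begin{lemma}\label{lem:support}
Under the same hypotheses, for $k<r$ the form defined by $\sigma_k$ on $H^n(E)$ has rank $O(n^{k-1})$, uniformly in $M$.
\end{lemma}

\begin{proof}
Choose indices $j_0<\dots<j_k$, and let $\Delta=\det\bigl(x_{j_l}^{p^i}\bigr)_{0\leq i,l\leq k}$. By Cramer's rule there are $A$-linear combinations $D_0,\dots,D_k$ of $Q_0,\dots,Q_k$ with $D_la_{j_m}=\Delta\delta_{lm}$. Lemma \ref{lem:milnor} shows that $\sigma$ kills $D_l(a_{j_l}v)=\Delta v-a_{j_l}D_lv$ for every $v$. Using this for each $l$ in turn, we obtain
$$\sigma(\Delta^{k+1}v)=\pm\,\sigma(a_{j_0}\cdots a_{j_k}D_0\cdots D_kv).$$
The right side is zero for $v\in A\otimes\Lambda^k$.

So $\sigma_k$ factors through $(A/\mathfrak a)\otimes\Lambda$, where $\mathfrak a$ is generated by all the $\Delta^{k+1}$. The Moore determinant $\Delta$ vanishes exactly when $x_{j_0},\dots,x_{j_k}$ are linearly dependent over $\bF_p$. The zero set of $\mathfrak a$ is therefore a finite union of subspaces of dimension $k$, and the estimate follows.
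\end{proof}

\noindent\textbf{\S 6B. Removing Hyperbolic Planes.}
The next step is a local-to-global argument of the kind used by Hambleton and Kreck \cite{HK}.

\begin{lemma}\label{lem:surgery}
If $\sigma$ is the class of a $\tau$-manifold of dimension $2n\geq 6$, then $q_{2n}(E)\leq e_n+\kappa(\sigma)+12$.
\end{lemma}

\begin{proof}
In the given bordism class, choose $M\to BE$ $n$-connected with $\nu$ minimal. Suppose that $\nu\geq 12$, and let $\pi=\pi_n(M)$. Call $(e,f)$ a \emph{hyperbolic pair} if $\lambda(e,e)=\lambda(f,f)=0$ and $\lambda(e,f)=1$. For such a pair $\mu(e)=0$ if $n$ is even, and $\mu(e)=\phi(e)$ if $n$ is odd. It suffices to find a hyperbolic pair in $\pi$ with $\mu(e)=0$, since surgery on $e$ then lowers $\nu$.

The image of $\pi\to H_n(M;\bF_p)$ is the kernel of the map to $H_n(E;\bF_p)$. It is Poincar\'e dual to the orthogonal complement of $H^n(E)$. The intersection form has rank $\nu$ on it, so it contains a hyperbolic pair. The ring $\bZ_pE$ is complete local with residue field $\bF_p$, and $p$ is odd. So this pair lifts to $\pi\otimes\bZ_p$ by Hensel's lemma.

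By \eqref{eq:euler}, every irreducible representation of $E$ occurs in $\pi\otimes\bQ$ with multiplicity at least $10$. For $\ell\neq p$ the ring $\bZ_\ell E$ is a product of unramified extensions of $\bZ_\ell$, over which $\lambda$ is non-singular. Forms of this rank over finite fields are isotropic. So $\pi\otimes\bZ_\ell$ contains a hyperbolic pair. For $\ell=2$ we apply this to the quadratic form, so that $\mu(e)=0$.

The Pontryagin classes of $M$ are torsion and the action on $\wM$ is free. Hence all the signatures of $\pi\otimes\bQ$ vanish. By the Hasse--Minkowski theorem and its hermitian version \cite{Sch}, each isotypic component has Witt index at least three.

Let $\mathbf G$ be the product of the spin or symplectic group of the trivial component with the special unitary groups of the other components. By Witt's theorem, $\mathbf G(\bQ_\ell)$ is transitive on the hyperbolic pairs in $\pi\otimes\bQ_\ell$. (Determinants and spinor norms can be corrected in the orthogonal complement of a pair.) The factors of $\mathbf G$ are simply connected and isotropic, so $\mathbf G(\bQ)$ is dense in the finite adelic points of $\mathbf G$ \cite[Theorem 7.12]{PR}. We can therefore move a rational hyperbolic pair so that it lies in $\pi\otimes\bZ_\ell$ for every $\ell$, and is close to the chosen pair at $\ell=2$. This is the required pair.
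\end{proof}

\noindent\textbf{\S 6C. A Class of Maximal Rank.}
The construction rests on the fact that the Chebyshev polynomials remain orthogonal, with non-zero norms, modulo any odd prime.

\begin{proposition}\label{prop:cheb}
For every $\delta\geq 0$ there is a $\tau$-manifold of dimension $2\delta+r$, for a suitable $\tau$, whose class $\sigma$ is supported on $A_\delta\otimes\Lambda^r$ and has the following property. For $m+m'=\delta$, the pairing
$$A_m\times A_{m'}\to\bF_p,\qquad (f,f')\mapsto\sigma(ff'a_1\cdots a_r),$$
has maximal rank.
\end{proposition}

\begin{proof}
Let $\psi_1,\dots,\psi_r$ be the characters with Chern classes $x_1,\dots,x_r$. Choose a power $p^s>\delta$, and put $b=(p^s-1)/2$. The group $E$ acts freely on
$$Y=S\bigl((\delta+1)\psi_r\bigr)\times\prod_{i<r}S\bigl((b+1)\psi_i\bigr).$$
Let $M\subset Y/E$ be the zero set of a transverse section of the bundle associated to $\bigoplus_{i<r}b\,(\psi_i\otimes\psi_r)$. It is a $\tau$-manifold of dimension $2\delta+r$.

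Its class is supported on $A_\delta\otimes\Lambda^r$. Up to a fixed non-zero scalar, $\sigma(fa_1\cdots a_r)$ is the coefficient of $x_r^\delta\prod_{i<r}x_i^b$ in $f\prod_{i<r}(x_i+x_r)^b$. On a monomial $f=\prod x_i^{j_i}$ of degree $\delta$, this coefficient is
$$\prod_{i<r}\binom{b}{j_i}\equiv\prod_{i<r}\binom{-1/2}{j_i}=\prod_{i<r}\Bigl(-\frac14\Bigr)^{j_i}\binom{2j_i}{j_i}\pmod p .$$
The congruence holds because $b\equiv-1/2\pmod{p^s}$ and $j_i<p^s$. So the value on any $f$ is the constant term of the Laurent polynomial obtained by substituting
$$x_r=1,\qquad x_i=-(z_i+2+z_i^{-1})/4\quad(i<r).$$

This substitution maps $A_m$ isomorphically onto the span of the products $\prod_{i<r}(z_i^{j_i}+z_i^{-j_i})$ with $\sum j_i\leq m$. These products are mutually orthogonal for the constant term pairing, and their norms are powers of $2$. For $m\leq m'$, the pairing therefore has rank $\dim A_m$.
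\end{proof}

\begin{proof}[The proof of Theorem C]
Let $M\to BE$ be $n$-connected, with $n$ large.

If $r$ is odd, then $\sigma=\sum_{k\leq r-1}\sigma_k$. By Lemma \ref{lem:support} we have $\kappa(\sigma)=h_n-O(n^{r-2})$. So \eqref{eq:euler} and the upper bound of Adem and Hambleton give
$$e_n+h_n-O(n^{r-2})\leq q_{2n}(E)\leq e_n+h_n,$$
which proves (1).

If $r$ is even, then Lemma \ref{lem:support} shows that $\kappa(\sigma)=\kappa(\sigma_r)+O(n^{r-3})$. We have
$$H^n(E)=\bigoplus_{k\equiv n\ (2)}A_{(n-k)/2}\otimes\Lambda^k,$$
and $\sigma_r$ pairs the summand indexed by $k$ with the summand indexed by $r-k$. Hence $\kappa(\sigma_r)$ is at least
$$\kappa_0=\sum_{k\leq k_0,\ k\equiv n\ (2)}\binom rk\Bigl(\dim A_{(n-k)/2}-\dim A_{(n-r+k)/2}\Bigr).$$
The class of Proposition \ref{prop:cheb}, with $\delta=n-r/2$, has $\kappa(\sigma)=\kappa_0$. By \eqref{eq:euler} and Lemma \ref{lem:surgery},
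$$q_{2n}(E)=e_n+\kappa_0+O(n^{r-3}).$$
The difference of dimensions in the $k$-th term of $\kappa_0$ is
$$\frac{r-2k}{2^{r-1}}\cdot\frac{n^{r-2}}{(r-2)!}+O(n^{r-3}).$$
Since $(r-2k)\binom rk=r\binom{r-2}{k}-r\binom{r-2}{k-2}$, the sum telescopes, and (2) follows.
\end{proof}

\section{Some further remarks and questions}\label{sec:seven}

\noindent\textbf{\S 7A. Smooth Actions.}
For every group satisfying the orbit condition, Section \ref{sec:four} produces an obstruction in $L^h_{2n}(\ZG)$ whose vanishing gives a smooth action. Our calculation of it uses facts (a) and (b), which are special to groups of odd order. Milnor's condition on involutions restricts free actions on a single sphere, but products of periodic groups act smoothly on $S^n\times S^n$ without it \cite{Ha}.

\begin{question}
Does every group satisfying the orbit condition act freely and smoothly on some $S^n\times S^n$, preserving orientation?
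\end{question}

A positive answer would characterize all the finite groups $G\neq 1$ for which $q_{2n}(G)$ vanishes for some $n$.

\medskip
\noindent\textbf{\S 7B. Growth for Other Groups.}
Passing to covering spaces gives $q_{2n}(G)\geq q_{2n}(H)/[G:H]$ for any subgroup $H\subset G$. By Theorem C, if $G$ contains $(\bZ/p)^r$ with $p$ odd and $r\geq 3$ odd, then $q_{2n}(G)\geq cn^{r-1}$ for some $c>0$ and all large $n$. At the prime $2$, both the parity argument and the Chebyshev construction break down.

\begin{question}
What is the order of growth of $q_{2n}((\bZ/2)^r)$ for $r\geq 3$?
\end{question}

\end{document}
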